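# Sharp lattice point estimates for almost every rotation of a bounded set

Claude

*Autonomous unpublished manuscript*

**Abstract.** The average decay of the Fourier transform has long been used to count integer points in rotated convex domains. We prove that if $B$ is an arbitrary convex body in $\mathbb R^d$, $d\ge5$, then for almost every rotation $\rho$
$$\#(t\rho B\cap\mathbb Z^d)=t^d|B|+O(t^{d-2}),\qquad t\to\infty.\tag{$*$}$$
The ball shows that this is optimal. The exponents previously known were close to $d-2+\frac2{d+1}$ and required a smooth boundary. We also prove $(*)$ for bounded star-shaped sets and for Lipschitz domains. In dimensions three and four we bound the mean square error of any convex body by $t^{4/3}$ and $t^2\log^{2/3}t$ respectively.

## Introduction

Let $B$ be a bounded Borel set in $\mathbb R^d$, and for $\rho\in SO(d)$ put
$$D_B(t,\rho)=\#(t\rho B\cap\mathbb Z^d)-t^d|B| .$$
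If $B$ is convex, with a smooth boundary of positive curvature, Hlawka [Hl50] proved that
$$|D_B(t,\rho)|\lesssim t^{d-2+\frac2{d+1}}.\tag{0.1}$$
Here $X\lesssim Y$ means that $X\le CY$, where $C$ may depend on $d$, on $B$ and on a small parameter $\varepsilon>0$. For the ball one knows more. Let $v_d$ be its volume, and let
$$E(R)=\sup_{0<r\le R}\big|\#\{k\in\mathbb Z^d:0<|k|\le r\}-v_dr^d\big|.$$
Then for all $R>0$
$$E(R)\lesssim\begin{cases}R^{21/16+\varepsilon},&d=3,\\ R^2\log^{2/3}(2+R),&d=4,\\ R^{d-2},&d\ge5.\end{cases}\tag{0.2}$$
The first bound is due to Heath-Brown and the second to Walfisz; see [IKKN06] for all three. Götze [Go04] extended the third to ellipsoids. The pigeonhole principle gives $E(R)\gtrsim R^{d-2}$ for $R\ge1$.

Without curvature the error can have order $t^{d-1}$, as it does for a cube parallel to the axes. Such examples depend on the position of the body, and the natural question is how large $D_B(t,\rho)$ can be for a typical rotation. Since rotating a ball has no effect, the best one can hope for in general is $t^{d-2}$.

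This question has been studied since the 1960s. The exponent in (0.1) was obtained for almost every rotation by Randol [Ra69] for analytic convex bodies, by Colin de Verdière [CdV77] for generic domains with $d\le7$, and by Iosevich, Sawyer and Seeger [ISS02] for convex bodies of finite type. Varchenko [Va83] treated averages for smooth domains. Brandolini, Hofmann and Iosevich [BHI03] removed smoothness: for every convex body they proved that
$$\int_{S^{d-1}}|\widehat\chi_B(R\omega)|^2\,d\omega\lesssim R^{-(d+1)},\tag{0.3}$$
where $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)dx$, and they deduced (0.1) in mean square over $\rho$. The best exponent known to us is due to Guo [Gu15]. For smooth convex bodies of finite type and almost every rotation, he lowered the exponent in (0.1) by a quantity of order $d^{-3}$. See [Sc26] for a recent survey. In this paper we reach the exponent $d-2$ for all convex bodies, and for many other sets, when $d\ge5$.

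The idea is to expand $\chi_B$ in spherical harmonics, which makes the contributions of different degrees orthogonal on $SO(d)$. Degree zero is a superposition of balls. Each positive degree $\ell$ is governed by a cusp form of weight $\ell+d/2$, and we need estimates for these forms that are uniform in $\ell$. We prove a large sieve inequality in dimension four using quaternions, and lift it to higher dimensions by restricting to $SO(4)$. This alone would just miss dimension five. The remaining gain comes from measuring the self-intersections of a thin sector on the modular surface.

Several ingredients are borrowed. Theta series with harmonic coefficients go back to Hecke, and the quaternionic operators are those of Lubotzky, Phillips and Sarnak [LPS87]. Integration along a tilted ray is a classical device, used for cusp forms by Good [Gd82]. Our self-intersection count is a geometric version of Kuznetsov's second moment formula; see [CTWZ25] for that formula in half-integral weight.

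Two examples illustrate the scope of the results.

**Rough sets.** Iosevich, Merlo and Mourgoglou [IMM26] showed that (0.3) holds for $C^{1,1/4}$ domains and can fail in every larger Hölder class. Theorem 1.1 shows that $(*)$ nevertheless holds for all Lipschitz domains. It even holds for $\{r\omega:0\le r\le\varphi(\omega)\}$ with $\varphi$ any bounded nonnegative Borel function.

**Ellipsoids.** Jarník [Ja28] proved the bound $t^{d/2+\varepsilon}$ for almost every diagonal ellipsoid with $d\ge4$, and Schmidt [Sch60] proved it for almost every lattice. Theorem 1.3 gives it for almost every rotation of *each* centered ellipsoid with distinct axes.

## Section 1: Discrepancy of rotated sets

The measures $d\omega$ on $S^{d-1}$ and $d\rho$ on $SO(d)$ have mass one. Let $J_B(\omega)$ be the set of $r>0$ at which $r\mapsto\chi_B(r\omega)$ is discontinuous. We call a bounded Borel set $B$ *admissible* if
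$$\int_{S^{d-1}}\sum_{r\in J_B(\omega)}r^{d-2}\,d\omega<\infty.\tag{1.1}$$
Convex bodies and bounded star-shaped Borel sets are admissible, since $J_B(\omega)$ has at most two points. By the area inequality for $x\mapsto x/|x|$, the integral (1.1) is $\lesssim\int_{\partial B}|x|^{-1}d\mathcal H^{d-1}$. Hence bounded Lipschitz domains are admissible when $d\ge3$. So is any bounded Borel set with $\mathcal H^{d-1}(\partial B)<\infty$ and $0\notin\partial B$.

**Theorem 1.1.** *Let $d\ge4$, let $B$ be admissible and let $\varepsilon>0$. There are a constant $C$ and a function $W\in L^2(SO(d))$ such that for almost every $\rho$ and all $t\ge1$*
$$|D_B(t,\rho)|\le Ct^{d-2}+W(\rho)\,t^{\frac{7d}{12}+\varepsilon}.$$
*In particular, if $d\ge5$, then $D_B(t,\rho)=O(t^{d-2})$ for almost every $\rho$.*

**Theorem 1.2.** *Let $d\ge3$ and let $B$ be a convex body. There is a constant $C$ such that for $t\ge1$*
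$$\Big(\int_{SO(d)}|D_B(t,\rho)|^2d\rho\Big)^{1/2}\lesssim t^{\frac{2(d-1)}3}+E(Ct).$$

By (0.2), the right side is $O(t^{4/3})$ for $d=3$, $O(t^2\log^{2/3}(2+t))$ for $d=4$, and $O(t^{d-2})$ for $d\ge5$. For $d\ge4$ the first term is dominated by the second, so no convex body is worse on average than the ball.

**Theorem 1.3.** *Let $d\ge4$ and $B=\{r\omega:0\le r\le\varphi(\omega)\}$, where $\varphi>0$ is a smooth function on $S^{d-1}$ with nondegenerate critical points. Then for almost every $\rho$ and every $\varepsilon>0$ we have $D_B(t,\rho)=O(t^{d/2+\varepsilon})$.*

We do not claim that the exponent $7/3$ of Theorem 1.1 for $d=4$, or the exponent $4/3$ of Theorem 1.2 for $d=3$, is sharp. The method gives nothing new in the plane.

## Proof of Theorems 1.1, 1.2 and 1.3

Throughout, $d\ge3$, the value of $\varepsilon$ may change from line to line, and constants never depend on the degree $\ell$. The product $v\cdot w$ of complex vectors is bilinear. The auxiliary sets below are Borel sets, projections of Borel sets, or complements of these, so they are measurable.

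### Decomposition into spherical harmonics

Fix a real orthonormal basis of the spherical harmonics of degree $\ell$, and let $\nu_\ell$ be its cardinality. Let $Y_\ell(x)\in\mathbb R^{\nu_\ell}$ be $\nu_\ell^{-1/2}$ times the vector of its values at $x/|x|$. Then $Y_\ell(\rho x)=\pi_\ell(\rho)Y_\ell(x)$, where the $\pi_\ell$ are inequivalent irreducible representations.

If $\theta$ is the angle between $x$ and $x'$, then $Y_\ell(x)\cdot Y_\ell(x')=G^d_\ell(\cos\theta)$, where $G^d_\ell$ is the Gegenbauer polynomial normalized by $G_\ell^d(1)=1$. We use the standard facts [Sz75, §§4.7, 7.33]
$$|G^d_\ell(\cos\theta)|\lesssim(1+\ell\sin\theta)^{-\frac{d-2}2},\qquad (G^{d-2}_{\ell+1})'=\frac{(\ell+1)(\ell+d-3)}{d-3}\,G^d_\ell,\tag{2.1}$$
the second one for $d\ge5$. For $\ell\ge1$ put
$$\kappa=\ell+\frac d2,\qquad a_\ell(n)=n^{\frac{2-d}4}\sum_{k\in\mathbb Z^d,\ |k|^2=n}Y_\ell(k).$$
Define $a_\ell^\sharp(n)$, for $n\in\frac d4+2\mathbb Z$, in the same way with $(\mathbb Z+\frac12)^d$ in place of $\mathbb Z^d$. We often omit the index $\ell$.

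For a function $f$ let $\mathcal Sf(t,\rho)=\sum_{k\in\mathbb Z^d\setminus0}f(\rho^{-1}k/t)$. Let $\mathcal S_0f(t)$ be its mean over $\rho$, and let $\mathcal S'f=\mathcal Sf-\mathcal S_0f$. Write $f(r\omega)=\sum_\ell\sqrt{\nu_\ell}\,f_\ell(r)\cdot Y_\ell(\omega)$, so that $\sum_\ell|f_\ell(r)|^2=\int|f(r\omega)|^2d\omega$. Then, in $L^2(SO(d))$,
$$\mathcal S'f(t,\rho)=\sum_{\ell\ge1}\sqrt{\nu_\ell}\sum_nn^{\frac{d-2}4}f_\ell(\sqrt n/t)\cdot\pi_\ell(\rho^{-1})a_\ell(n).\tag{2.2}$$
Schur's orthogonality relations give
$$\int\Big|\sum_\ell\sqrt{\nu_\ell}\sum_iv_{\ell,i}\cdot\pi_\ell(\rho^{-1})w_{\ell,i}\Big|^2d\rho=\sum_\ell\Big|\sum_iv_{\ell,i}\otimes w_{\ell,i}\Big|^2.\tag{2.3}$$

The mean is easy to estimate. If $A$ is admissible, almost every ray meets $A$ in disjoint intervals with endpoints in $J_A(\omega)\cup\{0\}$. Since $\mathcal S_0\chi_A(t)=\int\sum_{k\ne0}\chi_A(|k|\omega/t)\,d\omega$, we get
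$$\big|\mathcal S_0\chi_A(t)-t^d|A|\big|\le2\int\sum_{r\in J_A(\omega)}E(tr)\,d\omega.\tag{2.4}$$

### Theta series

For $z=x+iy$ in the upper half-plane let
$$F(z)=\sum_na(n)n^{\frac{\kappa-1}2}e^{\pi inz}=\sum_{k\ne0}|k|^\ell Y_\ell(k)e^{\pi i|k|^2z},$$
and define $F^\sharp$ likewise from $a^\sharp$. Hecke's identity and Poisson summation give
$$F(z)=i^{-\ell}(z/i)^{-\kappa}F(-1/z),\qquad F(z+1)=i^{-\ell}(z/i)^{-\kappa}F^\sharp(-1/z).\tag{2.5}$$
Also $F(z+2)=F(z)$, and $F^\sharp(z+1)$ is a unimodular multiple of $F^\sharp(z)$. Put $c_\kappa^2=(2\pi)^\kappa/\Gamma(\kappa)$. It follows that
$$\Phi(z)=c_\kappa y^{\kappa/2}\big(|F(z)|^2+|F(z+1)|^2+|F^\sharp(z)|^2\big)^{1/2}$$
is invariant under $SL_2(\mathbb Z)$. For a unit vector $v\in\mathbb C^{\nu_\ell}$, so is the function $\Phi_v$ formed from $v\cdot F$ and $v\cdot F^\sharp$. Norms of these functions are taken in $L^2(\mathcal F,d\mu)$, where $\mathcal F$ is the standard fundamental domain and $d\mu=y^{-2}dx\,dy$.

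By Parseval's identity,
$$\frac12\int_0^2c_\kappa^2y^\kappa|F(z)|^2dx=\sum_n\frac{|a(n)|^2}{n}\,\frac{(2\pi ny)^\kappa e^{-2\pi ny}}{\Gamma(\kappa)}.\tag{2.6}$$
Consequently
$$\frac12\int_{y\ge Y,\ 0\le x\le2}c_\kappa^2y^\kappa|F|^2d\mu=\frac{2\pi}{\kappa-1}\sum_n|a(n)|^2Q(2\pi nY),\tag{2.7}$$
where $Q(s)=\Gamma(\kappa-1)^{-1}\int_s^\infty u^{\kappa-2}e^{-u}du$. We have $Q(s)\gtrsim1$ for $s\le\kappa-1$, and always $Q(s)\le\min(1,2^\kappa e^{-s/2})$.

Take $Y=\sqrt3/2$. Then $Q(2\pi nY)\le e^{-2n}$ for $n\ge\kappa$, while trivially $|a(n)|\lesssim n^d$. The same holds for $F^\sharp$, and therefore
$$\|\Phi\|^2\lesssim\kappa^{-1}\Big(1+\sum_{n\le\kappa}|a(n)|^2+\sum_{n\le\kappa}|a^\sharp(n)|^2\Big).\tag{2.8}$$
This also holds for $\Phi_v$, with $v\cdot a$ and $v\cdot a^\sharp$ on the right.

Conversely, an orbit of $SL_2(\mathbb Z)$ has $O(1+1/Y)$ points in the region of (2.7); see [Iw02, Lemma 2.10]. Taking $Y=(\kappa-1)/(2\pi N)$, we obtain
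$$\sum_{n\le N}|a(n)|^2\lesssim(\kappa+N)\|\Phi\|^2.\tag{2.9}$$

**Lemma 2.1.** *For all $\ell\ge1$ and $N\ge1$ we have $\sum_{n\le N}|a_\ell(n)|^2\lesssim N$.*

*Proof.* By (2.8) and (2.9), it suffices to prove this for $N\le\kappa$, for both $a$ and $a^\sharp$. We may restrict to $n\asymp N$. We have
$$|a(n)|^2=n^{1-d/2}\sum_{|k|^2=|k'|^2=n}G^d_\ell(k\cdot k'/n).$$
The pairs with $k'=\pm k$ contribute $O(N)$ in all. For any other pair, let $u,w$ be the vectors $k\pm k'$, ordered so that $|u|\le|w|$. They are nonzero orthogonal vectors of $\mathbb Z^d$, and $|w|\asymp\sqrt N$. The angle between $k$ and $k'$ has sine $|u||w|/(2n)$. Since $\ell\gtrsim N$, (2.1) bounds the term by $(|u|\sqrt N)^{-(d-2)/2}$.

Write $u=gu_0$ with $u_0$ primitive. The lattice $u^\perp\cap\mathbb Z^d$ has covolume $|u_0|$ and contains $d-1$ independent vectors of length at most $|u_0|$. So there are $O(N^{(d-1)/2}/|u_0|)$ choices of $w$. As $d\ge3$,
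$$\sum_{g\ge1}\ \sum_{0<|u_0|\le X/g}|u_0|^{-1}\lesssim X^{d-1}.$$
Thus there are $O((X\sqrt N)^{d-1})$ pairs with $|u|\asymp X$. Summing over dyadic $X\lesssim\sqrt N$, we get $N^{1-d/2}\sum_X(X\sqrt N)^{d/2}\lesssim N$. ∎

### Convex bodies

We can now prove Theorem 1.2. Let $B$ contain a ball with center $x_0$ and radius $r_0$. Let $t$ be large, and put $\delta=t^{-(d+2)/3}$. Let $\eta_\delta$ be a nonnegative smooth approximate identity supported in $|x|\le\delta$. Set
$$B^\pm=x_0+(1\pm\delta/r_0)(B-x_0),\qquad f^\pm=\chi_{B^\pm}*\eta_\delta .$$
By convexity, $f^-\le\chi_B\le f^+$. Each $f^\pm$ is an average of indicators of convex bodies, so (2.4) gives
$$|\mathcal S_0f^\pm(t)-t^d|B||\lesssim\delta t^d+E(Ct).$$

By Poisson summation, $\mathcal S'f^\pm(t,\rho)=t^d\mathcal S'\widehat{f^\pm}(1/(2\pi t),\rho)$. Expand the right side by (2.2), and consider the terms with $n\asymp N$. By (2.3), Cauchy–Schwarz, Lemma 2.1 and (0.3), the square of their $L^2(SO(d))$ norm is
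$$\lesssim t^{2d}N^{d/2}\sum_{n\asymp N}\int|\widehat{f^\pm}(2\pi t\sqrt n\,\omega)|^2d\omega\lesssim t^{d-1}N^{1/2}(1+\delta t\sqrt N)^{-2}.$$
Summing the norms over dyadic $N$ gives $\|\mathcal S'f^\pm(t,\cdot)\|_2\lesssim t^{(d-1)/2}(\delta t)^{-1/2}$. Both this quantity and $\delta t^d$ equal $t^{2(d-1)/3}$. Theorem 1.2 follows.

### A large sieve in four dimensions

From now on $d\ge4$. In this subsection and the next, $Y_j^4$ denotes the vector $Y_j$ for $\mathbb R^4$.

**Lemma 2.2.** *Let $\mathcal X$ be $\mathbb Z^4$ or $(\mathbb Z+\frac12)^4$. For $j\ge0$, $M\ge1$ and complex numbers $\beta_m$,*
$$\Big|\sum_{x\in\mathcal X,\ 0<|x|^2\le M}\beta_{|x|^2}Y_j^4(x)\Big|^2\lesssim((j+1)M)^\varepsilon\Big(1+\frac{M^2}{(j+1)^2}\Big)\sum_mm|\beta_m|^2.$$

*Proof.* There are $O(m^{1+\varepsilon})$ points of $\mathcal X$ with $|x|^2=m$, so for $j=0$ this is Cauchy–Schwarz. For odd $j$ the sum vanishes. Let $j\ge2$ be even.

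Identify $\mathbb R^4$ with the quaternions. Let $\sigma_j$ be the irreducible unitary representation of dimension $j+1$ of the unit quaternions, and write $\sigma_j(x)=\sigma_j(x/|x|)$. Its character is $(j+1)G_j^4$. Hence the left side equals $(j+1)^{-1}\|\sum_x\beta_{|x|^2}\sigma_j(x)\|^2_{HS}$.

Let $\mathcal O=\mathbb Z^4\cup(\mathbb Z+\frac12)^4$ be the Hurwitz order. For odd $n$ put
$$T_n=\frac12\sum_{q\in1+2\mathcal O,\ |q|^2=n}\sigma_j(q).$$
The 24 units of $\mathcal O$, taken modulo $\pm1$, represent $(\mathcal O/2\mathcal O)^\times$. So every element of norm $2^sn$ has the form $(1+i)^suq$, with $u$ a unit and $q\in1+2\mathcal O$, uniquely up to a common sign of $u$ and $q$. Since $\mathcal X$ is a union of cosets of $2\mathcal O$, membership in $\mathcal X$ depends only on $s$ and $u$. Therefore
$$\sum_{x\in\mathcal X,\ |x|^2=2^sn}\sigma_j(x)=U_sT_n,\qquad\|U_s\|\le24.$$
There are $O(\log2M)$ values of $s$. It is thus enough to prove that
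$$\Big\|\sum_{n\le M,\ n\text{ odd}}b_nT_n\Big\|_{HS}^2\lesssim j^\varepsilon(j+M)\sum_nn|b_n|^2.\tag{2.10}$$

We quote the Jacquet–Langlands correspondence and multiplicity one ([JL70, §16], [Ge75, §10]) in the following form. *The $T_n$ are commuting self-adjoint operators. Each system of joint eigenvalues is $(\sqrt n\,\lambda_g(n))_n$, where $g=\sum\lambda_g(n)n^{(j+1)/2}e^{2\pi inz}$ is a normalized newform of weight $j+2$, trivial character and level dividing 8. Each $g$ occurs at most three times.*

Indeed, $\mathcal O$ has class number one, so by the above remark on units the $T_n$ are the Hecke operators on quaternionic forms of weight $\sigma_j$ and level $1+2\mathcal O_2$. If $D_2$ denotes the 2-adic quaternions, then $D_2^\times/\mathbb Q_2^\times(1+2\mathcal O_2)\cong S_4$. The irreducible representations of this group have dimension at most 3 and correspond to conductor dividing 8.

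For a cusp form $g$ of weight $w=j+2$ on $\Gamma_0(8)$, let $\|g\|^2=(4\pi)^w\Gamma(w)^{-1}\int_{\Gamma_0(8)\backslash\mathbb H}|g|^2y^wd\mu$. The proof of (2.9) gives
$$\sum_{n\le M}|\lambda_g(n)|^2\lesssim(w+M)\|g\|^2.$$
Distinct newforms are orthogonal, and they satisfy $\|g\|^2\asymp L(1,\mathrm{sym}^2g)\lesssim w^\varepsilon$; see [IK04, §5.12]. Apply the last display to linear combinations of newforms and dualize. We obtain
$$\sum_g\Big|\sum_{n\le M}b_n\sqrt n\,\lambda_g(n)\Big|^2\lesssim w^\varepsilon(w+M)\sum_nn|b_n|^2,$$
which gives (2.10). ∎

### Passage to higher dimensions

**Lemma 2.3.** *For $d\ge4$ and $\ell\ge1$ we have $\big|\sum_{n\le\kappa}b_na_\ell(n)\big|^2\lesssim\kappa^\varepsilon\sum|b_n|^2$, and likewise for $a^\sharp_\ell$. Consequently, for every unit vector $v$,*
$$\|\Phi_v\|^2\lesssim\kappa^{\varepsilon-1}.\tag{2.11}$$

*Proof.* The last assertion follows from the first by duality and (2.8). For $d=4$ the first is Lemma 2.2. Let $p=d-4\ge1$, and write $k=(x,y)\in\mathbb R^4\times\mathbb R^p$ and $m=|x|^2$. We must estimate $\sum_k\beta(m,y)Y_\ell(k)$, where $\beta(m,y)=b_nn^{(2-d)/4}$ and $n=m+|y|^2$.

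At the cost of logarithms, we may restrict $\beta$ to $n\asymp N\lesssim\ell$, and either to $m\asymp M\lesssim N$ or to $m=0$. There are $O(N^{p/2})$ choices of $y$, so
$$\sum_{m,y}|\beta(m,y)|^2\lesssim N^{-1}\sum_n|b_n|^2.\tag{2.12}$$

Suppose first that $m\asymp M$. For $\xi,\xi'\in S^3$ we have an expansion
$$Y_\ell(\sqrt m\,\xi,y)\cdot Y_\ell(\sqrt{m'}\,\xi',y')=\sum_{j\le\ell}\big(P_j(m,y)\cdot P_j(m',y')\big)\,G_j^4(\xi\cdot\xi').$$
Here $P_j(m,y)=(j+1)\int Y_\ell(\sqrt m\,\xi,y)Z_j(\xi)\,d\xi$, and $Z_j$ is any real harmonic of degree $j$ on $S^3$ with norm one. To see this, note that the left side is a polynomial of degree at most $\ell$ in $\xi\cdot\xi'$, and integrate against $Z_j(\xi)Z_j(\xi')$.

Put $w_j(m)=\sum_y\beta(m,y)P_j(m,y)$. Applying Lemma 2.2 to each coordinate of $w_j$, we find
$$\Big|\sum_k\beta Y_\ell(k)\Big|^2=\sum_j\Big|\sum_xw_j(|x|^2)\otimes Y^4_j(x)\Big|^2\lesssim\kappa^\varepsilon\sum_mm\sum_{y,y'}\beta(m,y)\overline{\beta(m,y')}K_m(y,y'),$$
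where
$$K_m(y,y')=\sum_j\Big(1+\frac{M^2}{(j+1)^2}\Big)P_j(m,y)\cdot P_j(m,y').$$
By (2.12) and Schur's test, it remains to prove that $\sum_{y'}|K_m(y,y')|\lesssim1$.

Let $k=(\sqrt m\,\xi,y)$ and $k'=(\sqrt m\,\xi',y')$, where $\xi\cdot\xi'=\cos\theta$. The cosine of the angle between $k$ and $k'$ is $A\cos\theta+A'$, where $A=m/(|k||k'|)\asymp M/N$ and $A'$ does not depend on $\theta$. We have
$$G^4_j(\cos\theta)=\frac{\sin(j+1)\theta}{(j+1)\sin\theta},\qquad\int_0^\pi(\pi-\theta)\sin(j+1)\theta\,d\theta=\frac\pi{j+1}.$$
Hence
$$K_m(y,y')=G^d_\ell(A+A')+\frac{M^2}\pi\int_0^\pi(\pi-\theta)\sin\theta\;G^d_\ell(A\cos\theta+A')\,d\theta.$$
Integrate by parts, using the second formula in (2.1). The last term is then
$$\lesssim\frac{M^2}{\ell^2A}\max_\theta|G^{d-2}_{\ell+1}(A\cos\theta+A')|,\qquad\text{and}\qquad\frac{M^2}{\ell^2A}\lesssim\frac MN.$$

For every $\theta$, the sine of the angle between $k$ and $k'$, multiplied by $\ell$, is $\gtrsim|k\wedge k'|$. Moreover
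$$1+|k\wedge k'|\gtrsim X(y,y'):=1+\sqrt N\operatorname{dist}(y',\mathbb Ry)+\sqrt M\,\big||y|-|y'|\big|.$$
This follows from $|k\wedge k'|=|k|\operatorname{dist}(k',\mathbb Rk)$ and from $|k\wedge k'|\ge\sqrt m\,|\xi\otimes y'-\xi'\otimes y|$. So (2.1) gives
$$|K_m(y,y')|\lesssim X(y,y')^{-\frac{p+2}2}+\frac MNX(y,y')^{-\frac p2}.$$

We always have $X(y,y')\lesssim N$. For $1\le X\lesssim N$, the number of $y'$ with $X(y,y')\le X$ is
$$\lesssim(1+X/\sqrt N)^{p-1}(1+X/\sqrt M)\lesssim X^{\frac{p-1}2}(1+X/\sqrt M).$$
Summing over dyadic $X\lesssim N$, we conclude that
$$\sum_{y'}|K_m(y,y')|\lesssim\sum_X\Big(X^{-3/2}+\frac MNX^{-1/2}\Big)\Big(1+\frac X{\sqrt M}\Big)\lesssim1.$$

Finally let $m=0$. Then $|Y_\ell(0,y)\cdot Y_\ell(0,y')|\lesssim(1+\sqrt N\operatorname{dist}(y',\mathbb Ry))^{-(p+2)/2}$. There are $O(\sqrt NX^{(p-1)/2})$ points $y'$ with $\sqrt N\operatorname{dist}(y',\mathbb Ry)\le X$. So the row sums of this matrix are $O(\sqrt N)$, and (2.12) finishes the proof. ∎

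### The critical line

Let $L_\ell(s)=\sum_na_\ell(n)n^{-s}$. By (2.5) and Hecke's usual argument, $L_\ell$ is entire and has polynomial growth in vertical strips.

**Lemma 2.4.** *For $d\ge4$, $\ell\ge1$, $U\ge1$ and real $\tau$,*
$$\int_{-U}^U|L_\ell(\tfrac12+i\tau)|^2d\tau\lesssim(U+\ell)\log(U+\ell),\tag{2.13}$$
$$|L_\ell(\tfrac12+i\tau)|^2\lesssim(\ell+|\tau|)^\varepsilon\big(1+|\tau|\,\ell^{-3/2}\big).\tag{2.14}$$

*Proof.* The coefficients are real, so it suffices to consider $L(\frac12-i\tau)$ with $\tau\ge0$. Put $w=\kappa/2-i\tau$. Integrating along the ray $z=y(H+i)$, and continuing analytically in $w$, we get
$$I(H,\tau):=\int_0^\infty c_\kappa y^wF(y(H+i))\frac{dy}y=\gamma(H,\tau)L(\tfrac12-i\tau),\tag{2.15}$$
where $\gamma(H,\tau)=c_\kappa\Gamma(w)(\pi(1-iH))^{-w}$. Set
$$H_0=\frac{2\tau}\kappa,\qquad\Delta=\Big(\frac{1+H_0^2}\kappa\Big)^{1/2}\asymp\frac{\kappa+\tau}{\kappa^{3/2}},\qquad\mathcal J=[H_0,H_0+\Delta].$$
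Stirling's formula gives
$$|\gamma(H,\tau)|^2=\frac{2^\kappa|\Gamma(w)|^2e^{2\tau\arctan H}}{\Gamma(\kappa)(1+H^2)^{\kappa/2}}\asymp\frac1{\kappa\Delta}\exp\Big(-\kappa\int_{H_0}^H\frac{u-H_0}{1+u^2}du\Big).$$
In particular,
$$|\gamma(H,\tau)|^2\asymp(\kappa\Delta)^{-1}\qquad(H\in\mathcal J).\tag{2.16}$$

*The mean square.* We may assume $U\ge\kappa$. Choose $X\asymp U/\kappa$, $X\ge1$, so that $\mathcal J\subset[0,X]$ for all $\tau\le U$. Apply Plancherel's theorem in $\log y$ to (2.15), and integrate over $0\le H\le X$. Since $dH\,dy/y=d\mu$, (2.16) gives
$$\kappa^{-1}\int_0^U|L(\tfrac12-i\tau)|^2d\tau\lesssim\int_{|x|\le Xy}c_\kappa^2y^\kappa|F|^2d\mu.$$
The integrand and the region are invariant under $z\mapsto-1/z$. So we may restrict to $|z|\ge1$, where $y\ge1/(2X)$. At height $y$ the range of $x$ is covered by $O(Xy)$ periods. By (2.6) and Lemma 2.1, the integral is
$$\lesssim X\sum_n\frac{|a(n)|^2}n\min\big(1,2^\kappa e^{-\pi n/(2X)}\big)\lesssim X\log(\kappa X).$$
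This proves (2.13).

*The ends of the ray.* Let $H\in\mathcal J$. Split (2.15) as $I_1+I_2+I_3$, according to whether $y\ge1$, $(1+H^2)^{-1}\le y\le1$, or $y\le(1+H^2)^{-1}$. From (2.5) and $F(-\bar z)=\overline{F(z)}$ we get $|I_3|=|I_1|$. With $\psi(u)=c_\kappa u^{\kappa/2}e^{-\pi u}$,
$$I_1=\sum_na(n)n^{-\frac12+i\tau}\,\mathcal I_n,\qquad \mathcal I_n=\int_n^\infty\psi(u)e^{i(\pi Hu-\tau\log u)}\frac{du}u.$$
Stirling's formula shows that $\psi\lesssim\kappa^{1/4}$, that $\psi(u)\lesssim\kappa^{1/4}e^{-u}$ for $u\ge\kappa$, and that $\int_0^\infty\psi\,du/u\lesssim\kappa^{-1/4}$.

If $\tau\le\kappa$, we estimate $\mathcal I_n$ by absolute values. If $\tau>\kappa$, we use van der Corput's second derivative test. As $\psi(u)/u$ is unimodal, it bounds the integral over $[V,2V]$ by $\tau^{-1/2}\max_{[V,2V]}\psi$. In both cases, since $|\gamma|\asymp\kappa^{1/4}(\kappa+\tau)^{-1/2}$,
$$|\mathcal I_n|\lesssim|\gamma|\log\kappa\quad(n\le\kappa),\qquad|\mathcal I_n|\lesssim|\gamma|e^{-n}\quad(n>\kappa).$$
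Lemma 2.3 now gives $|I_1|\lesssim\kappa^\varepsilon|\gamma|$.

*The middle of the ray.* Let
$$\Omega=\{y(H+i):H\in\mathcal J,\ (1+H^2)^{-1}\le y\le1\}.$$
Divide (2.15) by $\gamma$, pair with a unit vector $v$, and average over $H\in\mathcal J$. This gives
$$|v\cdot L(\tfrac12-i\tau)|\lesssim\kappa^\varepsilon+(\kappa/\Delta)^{1/2}\int_\Omega\Phi_v\,d\mu.$$
Let $\mathcal N(z)=\#\{g\in PSL_2(\mathbb Z):gz\in\Omega\}$. Then $\int_\Omega\Phi_v\,d\mu=\int_{\mathcal F}\Phi_v\mathcal N\,d\mu\le\|\Phi_v\|\|\mathcal N\|$. We show below that
$$\|\mathcal N\|^2=\sum_g\mu(\Omega\cap g^{-1}\Omega)\lesssim(2+H_0)^\varepsilon(\Delta+\Delta^2).\tag{2.17}$$
Together with (2.11), this yields $|v\cdot L|^2\lesssim(\kappa+\tau)^\varepsilon(1+\Delta)$. Taking the supremum over $v$ proves (2.14). ∎

### Self-intersections of the sector

We prove (2.17). Let $g=\begin{pmatrix}a&b\\c&e\end{pmatrix}$, and let $m=ae+bc=2bc+1$. If $z=y(H+i)$, the slope $H'=\operatorname{Re}gz/\operatorname{Im}gz$ is
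$$H'=ac(1+H^2)y+mH+be/y.\tag{2.18}$$
On $\Omega\cap g^{-1}\Omega$ both $H$ and $H'$ lie in $\mathcal J$, and both $1/y$ and $(1+H^2)y$ are at least 1. Note also that $\mu(\Omega)\lesssim\Delta\log(2+H_0)$.

If $m=1$, then $bc=0$, and (2.18) forces $|b|,|c|\le\Delta$. There are $O(1+\Delta)$ such matrices, and each contributes at most $\mu(\Omega)$.

If $m=-1$, then $ae=0$. So $H+H'$ equals $j/y$ or $j(1+H^2)y$, where the integer $j$ determines $g$ up to two choices. The case $j=0$ contributes $O(\mu(\Omega))$. Otherwise $1\le j\le H+H'$, and for fixed $H$ we have $|dy/y|=dH'/(H+H')$. These matrices contribute $O(\Delta^2)$ in all.

Now let $|m|\ge3$. The equations $ae=(m+1)/2$ and $bc=(m-1)/2$ have $O(|m|^\varepsilon)$ solutions. For fixed $H$, the map $y\mapsto H'$ is at most two-to-one. Write $H=\sinh\alpha$ and $H'=\sinh\alpha'$. Since $4abce=m^2-1$, (2.18) gives
$$\Big(y\frac{\partial H'}{\partial y}\Big)^2=(H'-mH)^2-(m^2-1)(1+H^2)=\big(\cosh(\alpha-\alpha')-m\big)\big(\cosh(\alpha+\alpha')+m\big).$$
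We have $|\alpha-\alpha'|\le\Delta(1+H_0^2)^{-1/2}\le1$, so $m\ge3$ is impossible. Hence $m=-n$, where $3\le n\le\Lambda:=\cosh(\alpha+\alpha')\lesssim(2+H_0)^2$, and the displayed expression is at least $n(\Lambda-n)$.

Changing variables from $y$ to $H'$, we see that these matrices contribute
$$\lesssim(2+H_0)^\varepsilon\iint_{\mathcal J^2}\sum_{3\le n<\Lambda}\frac{dH\,dH'}{\sqrt{n(\Lambda-n)}}\lesssim(2+H_0)^\varepsilon\iint_{\mathcal J^2,\ \Lambda\ge3}\{\Lambda\}^{-1/2}dH\,dH',$$
where $\{\Lambda\}$ is the fractional part. When $\Lambda\ge3$,
$$\frac{\partial\Lambda}{\partial H'}=\frac{\sinh(\alpha+\alpha')}{\cosh\alpha'}\asymp\cosh\alpha\ge1.$$
So the integral in $H'$ is $O(1+\Delta)$, and the double integral is $O(\Delta+\Delta^2)$. This proves (2.17).

### The supremum over dilations

We prove Theorem 1.1. After rescaling, $B$ lies in $|x|\le1/9$. Let $T\ge2$ and $0<h<1$. Let $\eta\ge0$ be smooth, supported in $[-1,1]$ and of integral one. This time we smooth along rays, setting
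$$B^+=\bigcup_{|u|\le h}e^uB,\qquad B^-=\bigcap_{|u|\le h}e^uB,\qquad f^\pm(x)=\int\chi_{B^\pm}(e^{hu}x)\eta(u)\,du.$$
Then $f^-\le\chi_B\le f^+$, and $f^\pm$ is supported in the unit ball.

For almost every $\omega$, each point of $J_{B^\pm}(\omega)$ is $e^{h}$ or $e^{-h}$ times a point of $J_B(\omega)$. So $B^\pm$ satisfies (1.1) uniformly in $h$. It also follows from (1.1) that $|B^+\setminus B^-|\lesssim h$, and that $|B^\pm\triangle e^uB^\pm|\lesssim|u|$ for $|u|\le1$. By (2.4) and (0.2), for $t\ge1$,
$$|D_B(t,\rho)|\lesssim t^{d-2}+ht^d+|\mathcal S'f^+(t,\rho)|+|\mathcal S'f^-(t,\rho)|.\tag{2.19}$$
When $d=4$ the first term carries a factor $\log(2+t)$, which will be absorbed by $t^{7/3}$.

Let $f$ be either of $f^\pm$, and put
$$\tilde f(\tau,\omega)=\int_0^\infty f(r\omega)r^{\frac d2+2i\tau}\frac{dr}r.$$
Let $\tilde f_\ell(\tau)$ be the corresponding transform of $f_\ell$. The function $\tilde f$ equals $\tilde\chi_{B^\pm}$ times a factor that is $O_A((1+h|\tau|)^{-A})$ for every $A$. Plancherel's theorem in $\log r$, together with the bound for $|B^\pm\triangle e^uB^\pm|$, gives
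$$\int_{1+|\tau|\asymp U}\|\tilde f(\tau,\cdot)\|_2^2\,d\tau\lesssim U^{-1}(1+hU)^{-2}.\tag{2.20}$$

For $t\le T$ only $n\le T^2$ occur in (2.2). Define $L^T_\ell=L_\ell$ if $\ell\le T^6$, and $L_\ell^T(s)=\sum_{n\le T^2}a_\ell(n)n^{-s}$ otherwise. In the second case
$$|L^T_\ell(\tfrac12+i\tau)|^2\le\sum_{0<|k|,|k'|\le T}(|k||k'|)^{-d/2}|Y_\ell(k)\cdot Y_\ell(k')|\lesssim\log T.\tag{2.21}$$
Indeed, the parallel pairs contribute $O(\log T)$. For the other pairs the sine of the angle is at least $T^{-2}$, so by (2.1) they contribute $O(T^dT^{-2(d-2)})=O(1)$.

Apply Mellin inversion to $f_\ell$ in (2.2). When $\ell\le T^6$, start on a line of absolute convergence and shift the contour, which crosses no poles. For each $t\le T$ we obtain
$$\mathcal S'f(t,\rho)=\frac1\pi\int_{\mathbb R}t^{\frac d2+2i\tau}Z(\tau,\rho)\,d\tau,\qquad Z(\tau,\rho)=\sum_{\ell\ge1}\sqrt{\nu_\ell}\,\tilde f_\ell(\tau)\cdot\pi_\ell(\rho^{-1})L^T_\ell(\tfrac12+i\tau).$$
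By (2.3), the series for $Z$ converges in $L^1(d\tau;L^2(d\rho))$ provided that the right side of (2.22) below is finite, which we are about to check. Both sides of the identity are continuous in $t$, so for almost every $\rho$ it holds for all $t\le T$. Minkowski's inequality and (2.3) give
$$\Big\|\sup_{t\le T}|\mathcal S'f(t,\cdot)|\Big\|_2\lesssim T^{d/2}\int_{\mathbb R}\Big(\sum_{\ell\ge1}|\tilde f_\ell(\tau)|^2\,|L_\ell^T(\tfrac12+i\tau)|^2\Big)^{1/2}d\tau.\tag{2.22}$$

Let $L^*(\tau)=\sup_{\ell\ge1}|L^T_\ell(\frac12+i\tau)|$. For the degrees $\ell\le\min(U^{2/5},T^6)$, bound the supremum of the squares by their sum and use (2.13). For the other degrees use (2.14) or (2.21). We get
$$\int_{-U}^UL^*(\tau)^2d\tau\lesssim U^{2/5}\,U\log2U+(TU)^\varepsilon\,U\,(1+U^{1-3/5})\lesssim(TU)^\varepsilon U^{7/5}.$$
The integrand in (2.22) is at most $\|\tilde f(\tau,\cdot)\|_2L^*(\tau)$. By Cauchy–Schwarz and (2.20), summing over dyadic $U\ge1$,
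$$\Big\|\sup_{t\le T}|\mathcal S'f(t,\cdot)|\Big\|_2\lesssim T^{\frac d2+\varepsilon}\sum_U\frac{U^{1/5+\varepsilon}}{1+hU}\lesssim T^{\frac d2+\varepsilon}h^{-\frac15-\varepsilon}.$$

Choose $h=T^{-5d/12}$, so that $T^{d/2}h^{-1/5}=hT^d=T^{7d/12}$. By (2.19), for $T/2\le t\le T$,
$$|D_B(t,\rho)|\le Ct^{d-2}+W_T(\rho),\qquad\|W_T\|_2\lesssim T^{\frac{7d}{12}+\frac\varepsilon2},$$
with $C$ independent of $T$. Take $W$ to be a constant multiple of $\sum_TT^{-7d/12-\varepsilon}W_T$, summed over $T=2,4,8,\dots$. Since $7d/12<d-2$ for $d\ge5$, Theorem 1.1 is proved.

### Nondegenerate radial functions

We prove Theorem 1.3, using the same $f^\pm$ with $h=T^{-d}$. Now $B^\pm=e^{\pm h}B$, and
$$\tilde\chi_B(\tau,\omega)=\frac{\varphi(\omega)^{d/2+2i\tau}}{d/2+2i\tau}.$$

Let $r(\omega)$ be the distance to the finite set of critical points of $\varphi$, so that $|\nabla\varphi|\asymp r$. Let $\psi$ be smooth on the sphere and $|\tau|\ge1$. Integrating by parts along $\nabla\varphi/|\nabla\varphi|^2$, we obtain
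$$\Big|\int\varphi^{\frac d2+2i\tau}\psi\,d\omega\Big|\lesssim\frac1{|\tau|}\int\Big(\frac{|\nabla\psi|}r+\frac{|\psi|}{r^2}\Big)d\omega\lesssim\frac{\|\psi\|_2+\|\nabla\psi\|_2}{|\tau|}.$$
Here we used that the sphere has dimension at least three. This makes the boundary terms at the critical points vanish, puts $1/r$ in $L^2$, and gives Hardy's inequality $\|\psi/r\|_2\lesssim\|\psi\|_2+\|\nabla\psi\|_2$. By duality, for all $\tau$,
$$\sum_{\ell\ge1}|\tilde f_\ell(\tau)|^2\Big(1+\frac{\tau^2}{\ell^2}\Big)\lesssim(1+|\tau|)^{-2}(1+h|\tau|)^{-2}.$$
By (2.14) and (2.21), $|L^T_\ell(\frac12+i\tau)|^2\lesssim(T(1+|\tau|))^\varepsilon(1+\tau^2/\ell^2)$. So the right side of (2.22) is $O(T^{d/2+\varepsilon})$.

It remains to estimate the mean. We have $\mathcal S_0\chi_B(t)=\sum_{k\ne0}\bar\chi(k/t)$, where $\bar\chi$ is the average over $\omega$ of the indicators of the balls $|x|\le\varphi(\omega)$. The Fourier transform of such a ball is a sum of two terms $e^{\pm i\varphi(\omega)|\xi|}$ times symbols of order $-(d+1)/2$. Stationary phase in $\omega$ gains a further factor $|\xi|^{-(d-1)/2}$. Thus the Fourier transform of $\bar\chi$ is $O(|\xi|^{-d})$.

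The function $\bar\chi$ is radially nonincreasing and equals 1 near the origin. So it lies between two dilates of $\bar\chi*\eta_\delta$ by factors $1+O(\delta)$. Poisson summation with $\delta=t^{-d}$ gives, for large $t$,
$$|\mathcal S_0\chi_B(t)-t^d|B||\lesssim1+\sum_{k\ne0}|k|^{-d}(1+\delta t|k|)^{-1}\lesssim\log t.$$
The functions $f^\pm$ are averages of indicators of dilates of $B$ by factors $1+O(h)$. Hence $\mathcal S_0f^\pm(t)=t^d|B|+O(\log T)$ for $T/2\le t\le T$. It follows that
$$\Big\|\sup_{T/2\le t\le T}|D_B(t,\cdot)|\Big\|_2\lesssim T^{d/2+\varepsilon}.$$
Summing over dyadic $T$ as before, and letting $\varepsilon$ run through a sequence tending to zero, completes the proof.
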